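\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
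\newcommand{\cR}{\mathcal R}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\Ui}{U^{\iota}_q}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\ii}{\mathbf i}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{A Kazhdan--Lusztig theorem for $\iota$quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cyclotomic Knizhnik--Zamolodchikov connection of a symmetric pair $\fk\subset\g$ turns representations of $\fk$ into a braided module category. De Commer, Neshveyev, Tuset and Yamashita conjectured that for $0<q<1$ it is unitarily equivalent to the module category given by the $\iota$quantum group and its $K$-matrix. We prove this for every irreducible symmetric pair. For integrable modules we obtain an equivalence at every complex $q$ which is not a root of unity. The argument passes to the commuting action of the ordinary quantum group on functions on the symmetric space, which is multiplicity free.
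\end{abstract}

\maketitle

\section{Introduction}

The Kohno--Drinfeld theorem \cite{Koh,Dr} comes in two strengths. Drinfeld identified the tensor category defined by the Knizhnik--Zamolodchikov (KZ) connection with that of the quantum group over $\C[[h]]$. Kazhdan--Lusztig \cite{KL} identified them at every irrational complex value of $h$. The second statement is not a formal consequence of the first: an equivalence over $\C[[h]]$ need not converge, and one which exists for generic $h$ may have poles at particular values. It is the second statement that is needed in the theory of compact quantum groups \cite{NT}.

When a boundary is added, the KZ connection is replaced by its cyclotomic version \cite{En,EE}, whose monodromy represents the braid group of type $B$. Brochier \cite{Br} computed this monodromy, for formal $h$, when the boundary is labelled by a Cartan subalgebra. This paper concerns a boundary labelled by a symmetric subalgebra, and numerical $h$.

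\subsection{Results}

Let $\theta$ be an involution of a semisimple complex Lie algebra $\g$, with fixed subalgebra $\fk$, and put $q=e^{\pi\ii h}$. There are two twist-braided module categories over the representations of $U_q(\g)$ attached to $\theta$:
\begin{itemize}
\item representations of $\fk$, with the associator and braid of the \emph{cyclotomic KZ connection}, and
\item representations of the \emph{$\iota$quantum group} $\Ui\subset U_q(\g)$ \cite{Le1,Kol1}, with the braid given by the universal $K$-matrix \cite{BW,BK,Kol2}.
\end{itemize}
For Hermitian pairs, both depend on one more real parameter.

\begin{conjecture}[{\cite[Conjecture 4.1]{DNTY1}}]\label{conj}
For $0<q<1$ these two twist-braided module $C^*$-categories are unitarily equivalent.
\end{conjecture}

De Commer, Neshveyev, Tuset and Yamashita proved this for $\g=\mathfrak{sl}_2$ in \cite{DNTY1}. In \cite{DNTY2} they proved its analogue over $\C[[h]]$ for all irreducible pairs, which is the strongest earlier result known to us. The conjecture in \cite{DNTY1} also includes a comparison with a third category, built from a Vogan diagram. We do not treat that category.

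Our main theorem is the following; the precise form is Theorem \ref{thm:precise}.

\begin{theorem}\label{thm:main}
Let $\fk\subset\g$ be any irreducible symmetric pair.
\begin{enumerate}
\item Conjecture \ref{conj} holds, for all real values of the extra parameter in the Hermitian case.
\item For every $h\in\C\setminus\Q$, the cyclotomic KZ category of integrable $\fk$-modules is equivalent, as a twist-braided module category, to the category of $\Ui$-modules occurring in finite-dimensional $U_q(\g)$-modules.
\end{enumerate}
\end{theorem}

In particular, the monodromy of the cyclotomic KZ connection is given by $R$- and $K$-matrices at every irrational $h$ (Corollary \ref{cor:KD}). We also get two algebraic statements, valid in all types whenever $q$ is not a root of unity. Finite-dimensional $U_q(\g)$-modules are completely reducible over $\Ui$, with the classical branching rules (Corollary \ref{cor:ss}). All their $\Ui$-intertwiners are generated by $U_q(\g)$-intertwiners and $K$-matrices (Corollary \ref{cor:FFT}).

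The strategy resembles that of Bodish--Motorin \cite{BM}, who follow Toledano Laredo \cite{TL}. To compute the monodromy of the boundary Casimir connection of $\mathfrak{so}_m\subset\mathfrak{sl}_m$, they trade the $\iota$quantum group for an ordinary quantum group which commutes with it. There the Kohno--Drinfeld theorem is available, and what remains is a comparison of scalars on a multiplicity-free decomposition. Their commuting action comes from spin Howe duality, which is special to their pair. We use instead the left and right actions on the functions on $G$. Taking invariants of $\fk$, or of $\Ui$, on one side leaves a multiplicity-free algebra for $\g$, or for $U_q(\g)$, on the other. See Figure \ref{fig}.

\begin{figure}[ht]
\[
\begin{tikzcd}[column sep=8em,row sep=3.5em]
\cM^{\KZ}\arrow[r,leftrightarrow,"\text{spherical duality}"]\arrow[d,"\text{Theorem \ref{thm:main}}"']
&\bigoplus_{\lambda\in\Lambda}L_\lambda\arrow[d,leftrightarrow,"\text{Kazhdan--Lusztig and scalars }t_\lambda"]\\
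\cM^{\iota}\arrow[r,leftrightarrow,"\text{quantum spherical duality}"']
&\bigoplus_{\lambda\in\Lambda}V_\lambda
\end{tikzcd}
\]
\caption{An equivalence of module categories amounts to one scalar for each spherical weight.}\label{fig}
\end{figure}

On the right of the figure, the formal equivalence of \cite{DNTY2} becomes a list of power series $t_\lambda(h)$. We use the $K$-matrix twice, to show that $t_\lambda t_{\lambda^*}$ and $t_\lambda/t_{\lambda^*}$ continue analytically with no zeros or poles at irrational $h$. Hence so does $t_\lambda$. Thus the formal equivalence converges, and it can be specialized.

\subsection{Further directions}

\begin{question}
At negative rational $h$, how are modules over the divided power form of $\Ui$ related to parabolic category $\mathcal O$ for the affine Lie algebra twisted by $\theta$?
\end{question}

\begin{question}
Does Theorem \ref{thm:main} extend to all finite-dimensional $\fk$-modules, for instance to the spin modules of $\mathfrak{so}_m\subset\mathfrak{sl}_m$?
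\end{question}

\begin{question}
Is $t_\lambda$, suitably normalized, a product of Gamma functions indexed by restricted roots?
\end{question}

\subsection*{Structure of the paper}
Section \ref{sec2} sets up the cyclotomic KZ category, and Section \ref{sec3} encodes it in a multiplicity-free algebra. Section \ref{sec4} states the results on quantum and $\iota$quantum groups which we quote. Section \ref{sec5} treats the quantum side of the duality and defines the scalars $t_\lambda$. Section \ref{sec6} continues them analytically. The main theorem and its corollaries are proved in Section \ref{sec7}. Two technical arguments are in the appendix.

\section{Cyclotomic KZ connection}\label{sec2}

\subsection{Symmetric pairs and spherical weights}

Let $G$ be the simply connected group of $\g$, let $K=G^\theta$, and let $\g=\fk\oplus\fp$ be the eigenspace decomposition of $\theta\ne\id$. We assume that the pair is irreducible, that is, $\g$ has no proper nonzero $\theta$-stable ideal. The group $K$ is connected and reductive, and $\fp^K=0$. A finite-dimensional $\fk$-module is \emph{integrable} if it comes from $K$.

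Choose a Cartan subalgebra $\h$ and simple roots $\alpha_i$, $i\in I=I_\bullet\sqcup I_\circ$, so that $\theta$ is in Satake form. Then $\theta=-w_\bullet\tau$ on the weight lattice $X$, where $\tau$ is a diagram involution and $w_\bullet$ is the longest element for $I_\bullet$. Call $i\in I_\circ$ \emph{split} if $\theta\alpha_i=-\alpha_i$. This means that $\tau i=i$ and that $i$ is not joined to $I_\bullet$.

For $\lambda\in X_+$ let $L_\lambda$ be the simple $\g$-module with highest weight vector $v_\lambda$, and put $\lambda^*=-w_0\lambda$. Let $\sigma$ be the diagram involution with $\sigma\lambda=\tau\lambda^*$. It differs from $\theta$ by an inner automorphism, so the twist $L_\lambda^\theta$ is isomorphic to $L_{\sigma\lambda}$.

\begin{theorem}[Cartan--Helgason; {\cite[Chapter V, \S4]{He}, \cite{Su}}]\label{thm:CH}
The space $\Hom_\fk(L_\lambda,\C)$ is zero unless $\lambda$ lies in
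\[
\Lambda:=X_+\cap(1-\theta)X=\{\lambda\in X_+\mid \lambda|_{\h^\theta}=0,\ \langle\alpha_i^\vee,\lambda\rangle\in2\Z\text{ for split }i\}.
\]
For $\lambda\in\Lambda$ it is spanned by a functional $f^0_\lambda$ with $f^0_\lambda(v_\lambda)=1$.
\end{theorem}

Every $\lambda\in\Lambda$ is fixed by $\tau$, so $\sigma\lambda=\lambda^*$ on $\Lambda$.

The pair is \emph{Hermitian} if $\fk$ has a nonzero center. In that case $\theta$ is inner, so $\sigma=\id$ and $\lambda=\lambda^*$ on $\Lambda$. The character group of $K$ is then infinite cyclic. We fix a generator $\chi_1$, and for $x\in\R$ we let $\chi_x$ be the character $x\chi_1$ of $\fk$. For any pair, $\chi_0$ is the trivial character.

\subsection{Parameters}

We work in one of two settings.
\begin{itemize}
\item[(A)] The pair is arbitrary, $x=0$, and $\gamma\subset\C$ is a simple smooth arc which starts at $0$ and contains no other rational number.
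\item[(B)] The pair is Hermitian, $x\in\R$, and $\gamma$ is a segment of $\ii\R$ starting at $0$.
\end{itemize}
Every $h\in\C\setminus\Q$ is the endpoint of an arc as in (A).

\begin{notation}
Let $\cR$ be the ring of germs of holomorphic functions of $h$ along $\gamma$. Taylor expansion at $0$ embeds it in $\C[[h]]$. We write $q^r=e^{\pi\ii hr}$. A quantity depending on $h$ and $x$ is \emph{polynomial in $x$} if each of its Laurent coefficients at $h=0$ is so.
\end{notation}

The ring $\cR$ is a principal ideal domain whose maximal ideals are the points of $\gamma$. An identity over $\cR$ can be checked in $\C[[h]]$. Units have logarithms, because $\gamma$ is contractible. Therefore
\begin{equation}\label{eq:root}
e\in\C[[h]]\ \text{ and }\ e^N\in\cR^\times\ \text{ for some }N\ge1\quad\Longrightarrow\quad e\in\cR^\times .
\end{equation}

\subsection{The module category}

Normalize the invariant form on $\g$ so that short roots have square length $2$. Let $\Omega=\Omega^\fk+\Omega^\fp$ be the split Casimir, and let $C$ be the Casimir of $\fk$ for the restricted form. On an integrable module the eigenvalues of $C$ are nonnegative rational numbers, and its kernel is the space of $\fk$-invariants.

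\begin{definition}
Let $M$ be a $\fk$-module, placed in tensor position $0$, and let $L$ be a $\g$-module. The \emph{cyclotomic KZ connection} with fiber $M\ot L^{\ot n}$ is
\[
d-h\sum_i(2\Omega^\fk_{0i}+C_i)\frac{dz_i}{z_i}
-h\sum_{i<j}\Big(\Omega_{ij}\frac{d(z_i-z_j)}{z_i-z_j}+(\Omega^\fk_{ij}-\Omega^\fp_{ij})\frac{d(z_i+z_j)}{z_i+z_j}\Big).
\]
\end{definition}

For $n=2$ and $w=z_1/z_2$ one gets the equation
\[
Y'=h\Big(\frac{2\Omega^\fk_{01}+C_1}{w}+\frac{\Omega_{12}}{w-1}+\frac{\Omega^\fk_{12}-\Omega^\fp_{12}}{w+1}\Big)Y .
\]
Its associator is $\Psi=Y_1^{-1}Y_0$, where $Y_0\sim w^{h(2\Omega^\fk_{01}+C_1)}$ at $0$ and $Y_1\sim(1-w)^{h\Omega_{12}}$ at $1$.

Let $\cD$ be the Drinfeld category of finite-dimensional $\g$-modules. Following the sign conventions of \cite{DNTY1,DNTY2}, its braiding is the flip composed with $q^{-\Omega}$. Let $\cM^{\KZ}_x$ be the category of $\fk$-modules $\chi_x\ot M$ with $M$ integrable. It is a right module category over $\cD$ with associator $\Psi$, and the isomorphisms
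\begin{equation}\label{eq:EKZ}
\cE^{\KZ}_{M,L}=q^{-(2\Omega^\fk_{01}+C_1)}\colon M\ot L\to M\ot L^\theta
\end{equation}
make it \emph{twist-braided} \cite{En,DNTY1}. This means that they are natural and satisfy two axioms, which express $\cE_{M\ot L',L}$ and $\cE_{M,L\ot L'}$ through $\cE_{M,L}$, $\cE_{M,L'}$ and the braiding. The term used in \cite{DNTY1} is ribbon twist-braided.

In setting (A) the residues at $w=0,1$ have rational eigenvalues. In setting (B) they have real eigenvalues while $h$ is imaginary. In neither case is there a resonance on $\gamma$, so all these structures are defined over $\cR$. We use the same names for their completions over $\C[[h]]$ and their specializations at points of $\gamma$. Both $\Psi$ and $\cE^{\KZ}$ are polynomial in $x$. For $h\in\ii\R$ the associators are unitary, and $\cM^{\KZ}_x$ is a module $C^*$-category.

\section{Spherical duality for $(\g,\fk)$}\label{sec3}

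We recall Ostrik's description of a module category by an algebra \cite{Os}, in the multiplicity-free case. See \cite{DY} for $C^*$-categories. Let $\cC$ be $\cD$, or a tensor category equivalent to it, with simple objects $V_\lambda$. The scalars may be $\cR$, $\C[[h]]$ or $\C$. We suppress associators.

\begin{definition}
Let $\cM$ be an idempotent complete module category over $\cC$. An object $m$ is \emph{spherical} if every object is a summand of some $m\ot V$, and $\Hom(m\ot V_\lambda,m)$ is free of rank one for $\lambda\in\Lambda$ and zero otherwise. Given generators $f_\lambda$ with $f_0=\id$, the \emph{structure constants} $a^\nu_{\lambda\mu}\in\Hom_\cC(V_\lambda\ot V_\mu,V_\nu)$ are defined by
\begin{equation}\label{eq:const}
f_\mu\circ(f_\lambda\ot\id)=\sum_{\nu\in\Lambda}f_\nu\circ(\id\ot a^\nu_{\lambda\mu}).
\end{equation}
They make $A=\bigoplus_{\lambda\in\Lambda}V_\lambda$ an associative algebra in $\operatorname{Ind}\cC$.
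\end{definition}

\begin{lemma}\label{lem:recon}
Let $m'\in\cM'$ be another spherical object, with generators $f'_\lambda$ and structure constants $b^\nu_{\lambda\mu}$. Module equivalences $\cM'\to\cM$ with $m'\ot V\mapsto m\ot V$ correspond, by $f'_\lambda\mapsto t_\lambda f_\lambda$, to families of units $(t_\lambda)_{\lambda\in\Lambda}$ such that
\begin{equation}\label{eq:t}
t_\lambda t_\mu\,a^\nu_{\lambda\mu}=t_\nu\,b^\nu_{\lambda\mu}\qquad\text{for all }\lambda,\mu,\nu\in\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Applying an equivalence to \eqref{eq:const} gives \eqref{eq:t}. Conversely, rigidity of $\cC$ gives isomorphisms
\begin{equation}\label{eq:hom}
\bigoplus_{\nu\in\Lambda}\Hom_\cC(V,V_\nu\ot W)\cong\Hom(m\ot V,m\ot W),\qquad u\mapsto(f_\nu\ot\id)\circ(\id\ot u).
\end{equation}
In these coordinates, the composite of $u\colon V\to V_\lambda\ot W$ and $u'\colon W\to V_\mu\ot Z$ has $\nu$-component $(a^\nu_{\lambda\mu}\ot\id)\circ(\id\ot u')\circ u$. Tensoring on the right with $\cC$ is done componentwise. So if \eqref{eq:t} holds, then multiplying the $\nu$-component by $t_\nu$ is a fully faithful module functor on the objects $m'\ot V$. It extends to their summands.
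\end{proof}

\begin{lemma}\label{lem:nondeg}
Work over $\C$ and let $\lambda\in\Lambda$. Then $a^0_{\lambda^*\lambda}\neq0$ if and only if $m$ is a direct summand of $m\ot V_\lambda$.
\end{lemma}

\begin{proof}
Let $c\colon V_0\to V_{\lambda^*}\ot V_\lambda$ be the inclusion of the unique trivial summand. By \eqref{eq:hom}, $u=(f_{\lambda^*}\ot\id)\circ(\id\ot c)$ spans $\Hom(m,m\ot V_\lambda)$. So $m$ is a summand if and only if $f_\lambda\circ u\ne0$. By \eqref{eq:const}, this composite is the scalar $a^0_{\lambda^*\lambda}\circ c$.
\end{proof}

Every $K$-module is a summand of a $G$-module. By Theorem \ref{thm:CH}, $\chi_x\in\cM^{\KZ}_x$ is therefore spherical, with generators $f^0_\lambda$.

\begin{notation}
From now on $b^\nu_{\lambda\mu}$ denotes the structure constants of $\chi_x\in\cM^{\KZ}_x$.
\end{notation}

They are polynomial in $x$. At $h=0$ they do not depend on $x$, and $v\mapsto(g\mapsto f^0_\lambda(gv))$ identifies the algebra they define with $\C[K\backslash G]$. Since $\cM_x^{\KZ}$ is semisimple at every point, Lemma \ref{lem:nondeg} shows that
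\begin{equation}\label{eq:bnonzero}
b^0_{\lambda^*\lambda}\ \text{ vanishes nowhere on }\gamma .
\end{equation}

\section{Quantum groups and their coideal subalgebras}\label{sec4}

\subsection{The Kazhdan--Lusztig equivalence}

Let $U_q(\g)$ have generators $E_i,F_i,K_\mu=q^\mu$, with $\mu\in\h$ rational, and coproduct
\[
\Delta(E_i)=E_i\ot1+K_i\ot E_i,\qquad\Delta(F_i)=F_i\ot K_i^{-1}+1\ot F_i .
\]
Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $[y]_i=(q_i^y-q_i^{-y})/(q_i-q_i^{-1})$. We consider only weight modules, and we adjoin $\h$ to the algebra, so that at $h=0$ we recover $U(\g)$. For $h\notin\Q$ adjoining $\h$ changes neither submodules nor morphisms.

Let $V_\lambda$ be the Weyl module over $\cR$, with highest weight vector $v_\lambda$. It is simple at every point of $\gamma$. Finite direct sums of the $V_\lambda$ form a braided tensor category $\cC$ over $\cR$.

\begin{theorem}[\cite{KL,NT}]\label{thm:KL}
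There is a braided tensor equivalence $\sF\colon\cD\to\cC$ over $\cR$, with $\sF(L_\lambda)=V_\lambda$, which is the identity at $h=0$.
\end{theorem}

\begin{remark}
This theorem is usually quoted for one value of $h$ at a time. We use that its proof is uniform in $h$. The functor, its tensor structure and the action of $E_i$ and $F_i$ are constructed from fixed $\g$-module maps, the braiding, the KZ associator, and normalizing scalars which are holomorphic and nonzero away from $\Q\setminus\{0\}$.
\end{remark}

Over $\C[[h]]$, any two tensor equivalences $\cD\to\cC$ which are the identity modulo $h$ are related by a monoidal isomorphism which is the identity modulo $h$. This is the uniqueness of the Drinfeld twist; see \cite[Section 5]{DNTY2}. Such isomorphisms always converge.

\begin{lemma}\label{lem:conv}
Let $\sF_1,\sF_2\colon\cD\to\cC$ be tensor equivalences over $\cR$. Every monoidal isomorphism $\eta\colon\sF_1\to\sF_2$ over $\C[[h]]$ is an isomorphism over $\cR$. If $\sF_1=\sF_2$, it acts on each simple object by a root of unity.
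\end{lemma}

\begin{proof}
The modules $\sF_1(L_\lambda)$ and $\sF_2(L_\lambda)$ have the same highest weight. Choose an isomorphism $\eta'$ between them over $\cR$, so that $\eta_{L_\lambda}=e\eta'$ with $e\in\C[[h]]$. For $N=\dim L_\lambda$ there is a split inclusion $L_0\to L_\lambda^{\ot N}$. It gives vectors $u_k\in\sF_k(L_\lambda)^{\ot N}$, for $k=1,2$, which vanish nowhere on $\gamma$. Since $\eta$ is monoidal, $e^N(\eta')^{\ot N}u_1=u_2$. Hence $e^N\in\cR^\times$, and \eqref{eq:root} applies. If $\sF_1=\sF_2$, take $\eta'=\id$ to get $e^N=1$.
\end{proof}

We use $\sF$ to regard $\cM^{\KZ}_x$ as a module category over $\cC$, and $b^\nu_{\lambda\mu}$ as a morphism of $\cC$.

\subsection{The $\iota$quantum group and its $K$-matrix}

\begin{definition}[\cite{Le1,Kol1}]
The $\iota$quantum group $\Ui\subset U_q(\g)$ is generated by $\h^\theta$, the $K_\mu$ with $\mu\in\h^\theta$, the $E_j,F_j$ with $j\in I_\bullet$, and
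\[
B_i=F_i+\varsigma_i\,T_{w_\bullet}(E_{\tau i})K_i^{-1},\qquad i\in I_\circ .
\]
Here $T_{w_\bullet}$ is Lusztig's automorphism. We take the standard parameters of \cite{DNTY1,DNTY2}, which define the coideal ``without parameters''. Each $\varsigma_i$ is a nonzero constant times a rational power of $q$.
\end{definition}

We have $\Delta(\Ui)\subset\Ui\ot U_q(\g)$, and $\Ui$ specializes to $U(\fk)$ at $h=0$. For $h\in\ii\R$ it is a $*$-subalgebra of the compact form of $U_q(\g)$ \cite{DNTY1}.

For split $i$ put $\tilde B_i=(q_i\varsigma_i)^{-1/2}B_i$, and let $\tilde b_i\in\fk$ be its value at $h=0$. Then $\Delta(\tilde B_i)=\tilde B_i\ot K_i^{-1}+1\ot\tilde B_i$. By Koornwinder's computation \cite{Koo}, on the simple $U_{q_i}(\mathfrak{sl}_2)$-module of dimension $n+1$,
\begin{equation}\label{eq:Koo}
[y]_iK_i^{-1}+\tilde B_i\quad\text{has eigenvalues}\quad[y+n-2k]_i,\qquad0\le k\le n .
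\end{equation}

The universal $K$-matrix \cite{BW,BK} is a natural isomorphism of $\Ui$-modules
\begin{equation}\label{eq:K}
\cK_V=\Upsilon\,\xi\,T_{w_\bullet}^{-1}T_{w_0}^{-1}\colon V\to V^\sigma .
\end{equation}
See \cite[Section 4]{DNTY2} for the standard parameters. Here $\xi$ acts on each weight space by a nonzero constant times a power of $q$. The quasi-$K$-matrix $\Upsilon$ is a series in the $E_i$ with constant term $1$. Its weight components are rational in a root of $q$, and are found recursively from their images under Lusztig's skew derivations. These derivations are jointly injective in positive degree whenever $q$ is not a root of unity, so $\Upsilon$ has no poles on $\gamma\setminus\{0\}$. As $\cK_V$ is also defined and invertible over $\C[[h]]$,
\begin{equation}\label{eq:Kunit}
\cK_V\ \text{ is an isomorphism over }\cR .
\end{equation}

Kolb \cite{Kol2} multiplies $1\ot\cK$ on both sides by $R$-matrices to get an element $\cE^\iota$, and proves that its image under $\id\ot\pi_V$ lies in $\Ui\ot\End(V)$ for every module $(V,\pi_V)$. The resulting maps $\cE^\iota_{M,V}\colon M\ot V\to M\ot V^\sigma$ make $\Ui$-modules a twist-braided module category, and $\cE^\iota_{V_0,V}=\cK_V$. This holds for indeterminate $q$, and for positive $q\ne1$ by \cite{DNTY1}. If $M$ is a summand of an object of $\cC$, then $\cE^\iota_{M,V}$ makes sense along all of $\gamma$ by \eqref{eq:Kunit}.

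\subsection{The formal comparison theorem}

Let $\cM^\iota_0$ be the category of direct summands of objects of $\cC$, viewed as $\Ui$-modules. Here is the comparison theorem of \cite{DNTY2} in categorical language.

\begin{theorem}[{\cite[Section 5]{DNTY2}}]\label{thm:formal}
Over $\C[[h]]$ there are a module equivalence $\widehat\sG\colon\cM^{\KZ}_0\to\cM^\iota_0$, which preserves the trivial module and is the identity modulo $h$, and a monoidal isomorphism $\eta_L\colon\sF(L^\theta)\to\sF(L)^\sigma$, such that
\begin{equation}\label{eq:braid}
(\id\ot\eta_L)\circ\widehat\sG(\cE^{\KZ}_{M,L})=\cE^\iota_{\widehat\sG(M),\sF(L)} .
\end{equation}
\end{theorem}

In \cite{DNTY2} the two braids are matched up to a central element of $G$, which we have absorbed into $\eta$. In the Hermitian case the associator there has additional parameters, which are zero for the standard coideal. By uniqueness of the Drinfeld twist, we may use the functor $\sF$ of Theorem \ref{thm:KL}. Lemma \ref{lem:conv} then gives
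\begin{equation}\label{eq:eta}
\eta\ \text{ is an isomorphism over }\cR .
\end{equation}

\section{Spherical duality for $(U_q(\g),\Ui)$}\label{sec5}

\subsection{Characters}

Define $\psi_x$ on the generators of $\Ui$ by
\[
\psi_x|_{\h^\theta}=\chi_x,\qquad\psi_x(K_\mu)=q^{\chi_x(\mu)},\qquad\psi_x(\tilde B_i)=[\chi_x(\tilde b_i)]_i\quad\text{for split }i,
\]
and by zero on the remaining generators. Thus $\psi_0$ is the counit.

\begin{lemma}\label{lem:char}
In setting (B) the following hold.
\begin{enumerate}
\item If $x\in\Z$, then $\widehat\sG(\chi_x)=\psi_x$.
\item For all $x\in\R$, $\psi_x$ is a $*$-character of $\Ui$ at each point of $\gamma$.
\item The operator $\cE^\iota_{\psi_x,V}$ is holomorphic on $\gamma\setminus\{0\}$, meromorphic at $0$, and polynomial in $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{app:char}.
\end{proof}

Let $\cM^\iota_x$ be the category of direct summands of the $\Ui$-modules $\psi_x\ot V$, for $V\in\cC$. These are the restrictions of $V$ to the coideal $(\psi_x\ot\id)\Delta(\Ui)$, so $x$ is the extra parameter of the introduction. Applying $\psi_x\ot\id$ to the coproduct shows that on $\psi_x\ot V$ the element $F_j$, $j\in I_\bullet$, acts as $F_j$, while $B_i$ acts as
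\begin{equation}\label{eq:Baction}
F_i+\psi_x(B_i)K_i^{-1}+\varsigma_iq^{c_ix}\,T_{w_\bullet}(E_{\tau i})K_i^{-1}
\end{equation}
for some $c_i\in\Q$. Only the first term lowers weights.

\subsection{Spherical functionals}

For generic $q$ and $x=0$, the next statement is Letzter's quantum Cartan--Helgason theorem \cite{Le2}. We need it at every point of $\gamma$.

\begin{proposition}\label{prop:sph}
In either setting and at each point of $\gamma$, the space $\Hom_{\Ui}(\psi_x\ot V_\lambda,\psi_x)$ is zero unless $\lambda\in\Lambda$. For $\lambda\in\Lambda$ it is spanned by a functional $f_\lambda$ with $f_\lambda(v_\lambda)=1$. This functional is defined over $\cR$ and is polynomial in $x$.
\end{proposition}

\begin{proof}
See Appendix \ref{app:sph}.
\end{proof}

So $\psi_x\in\cM^\iota_x$ is spherical over $\cR$, over $\C[[h]]$, and at each point of $\gamma$.

\begin{notation}
From now on $a^\nu_{\lambda\mu}$ denotes the structure constants of $\psi_x\in\cM^\iota_x$.
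\end{notation}

They are defined over $\cR$, are polynomial in $x$, and agree with $b^\nu_{\lambda\mu}$ at $h=0$.

\subsection{The formal equivalence as a list of scalars}

Write $k^\nu_V\colon V\to V_\nu\ot V^\sigma$ for the coordinates \eqref{eq:hom} of $(\id\ot\eta_L)\circ\cE^{\KZ}_{\chi_x,L}$, where $V=\sF(L)$. They are defined over $\cR$ by \eqref{eq:eta}, and are polynomial in $x$.

\begin{proposition}\label{prop:formalt}
In either setting there are series $t_\lambda\in1+h\C[[h]]$, $\lambda\in\Lambda$, which satisfy \eqref{eq:t} and
\begin{equation}\label{eq:tbraid}
\cE^\iota_{\psi_x,V}=\sum_\nu t_\nu\,(f_\nu\ot\id)\circ(\id\ot k^\nu_V)\qquad\text{for all }V\in\cC .
\end{equation}
If $x\in\Z$, then $\widehat\sG(f^0_\lambda)=t_\lambda f_\lambda$.
\end{proposition}

\begin{proof}
If $x\in\Z$, define $t_\lambda$ by the last formula, using Lemma \ref{lem:char}(1). Then \eqref{eq:t} follows from Lemma \ref{lem:recon}, and \eqref{eq:tbraid} is \eqref{eq:braid}. This covers setting (A).

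In setting (B) we have $\lambda=\lambda^*$. For $x\in\Z$, \eqref{eq:t} therefore gives
\[
t_\lambda=(b^0_{\lambda\lambda}/a^0_{\lambda\lambda})^{1/2}.
\]
Here we view $a^0_{\lambda\lambda}$ and $b^0_{\lambda\lambda}$ as scalars, by choosing a basis of $\Hom_\cC(V_\lambda\ot V_\lambda,V_0)$. They lie in $\C[x][[h]]$ and have the same nonzero constant term, which is independent of $x$. So the right side lies in $1+h\C[x][[h]]$, and we use it to define $t_\lambda$ for all $x$. Both sides of \eqref{eq:t} and of \eqref{eq:tbraid} are now polynomial in $x$, by Lemma \ref{lem:char}(3) and Proposition \ref{prop:sph}. They agree for $x\in\Z$, hence for all $x$.
\end{proof}

\section{$K$-matrices on spherical representations}\label{sec6}

\subsection{The square of the $K$-matrix}

For non-real $q$ there is no inner product with which to split off the trivial submodule of $V_\lambda$. We use a spectral projector instead. The eigenvalues are read off from the KZ side.

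\begin{proposition}\label{prop:product}
In either setting, $a^0_{\lambda^*\lambda}$ vanishes nowhere on $\gamma$ and $t_\lambda t_{\lambda^*}\in\cR^\times$, for all $\lambda\in\Lambda$.
\end{proposition}

\begin{proof}
By \eqref{eq:t} we have $t_\lambda t_{\lambda^*}a^0_{\lambda^*\lambda}=b^0_{\lambda^*\lambda}$ in a free module of rank one. By \eqref{eq:bnonzero} and Lemma \ref{lem:nondeg}, it is enough to show that $\psi_x$ is a direct summand of $\psi_x\ot V_\lambda$ at every point of $\gamma$. In setting (B) this module is unitary and has $\psi_x$ as a quotient, so there is nothing more to prove.

In setting (A), consider the $\Ui$-endomorphism $\cK_{V_\lambda^\sigma}\circ\cK_{V_\lambda}$ of $V_\lambda$. Using \eqref{eq:braid} twice, together with \eqref{eq:EKZ} and naturality, we get
\[
\cK_{V_\lambda^\sigma}\circ\cK_{V_\lambda}=z\cdot\widehat\sG(q^{-2C}),\qquad z=(\eta_{L_\lambda})^\sigma\circ\eta_{L_\lambda^\theta}.
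\]
By \eqref{eq:eta}, $z$ is an automorphism of $V_\lambda$ in $\cC$, that is, an element of $\cR^\times$. By \eqref{eq:Kunit}, the operator $Q=\widehat\sG(q^{-2C})$ is therefore defined over $\cR$. Put
\[
P=\prod_c\frac{Q-q^{-2c}}{1-q^{-2c}},
\]
where $c$ runs over the nonzero eigenvalues of $C$ on $L_\lambda$.

The kernel of $C$ is the line $L_\lambda^\fk$. So the expansion of $P$ at $0$ is the image under $\widehat\sG$ of the projector onto that line. In particular $P$ is regular at $0$, and it is a $\Ui$-linear idempotent of trace one whose image is the trivial module. Each $c$ is a nonzero rational number, so the denominators do not vanish on $\gamma\setminus\{0\}$. Hence $P$ is defined over $\cR$, and it has the same properties at every point of $\gamma$.
\end{proof}

\subsection{The $K$-matrix on spherical functionals}

\begin{proposition}\label{prop:ratio}
In either setting, $t_\lambda/t_{\lambda^*}\in\cR^\times$ for all $\lambda\in\Lambda$.
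\end{proposition}

\begin{proof}
In setting (B), $\lambda=\lambda^*$. In setting (A), fix a $\g$-isomorphism $j\colon L_\lambda^\theta\to L_{\lambda^*}$. The maps
\[
j\circ\cE^{\KZ}_{L_0,L_\lambda}\colon L_\lambda\to L_{\lambda^*}
\qquad\text{and}\qquad
\sF(j)\circ\eta_{L_\lambda}^{-1}\circ\cK_{V_\lambda}\colon V_\lambda\to V_{\lambda^*}
\]
are isomorphisms over $\cR$ in $\cM^{\KZ}_0$ and $\cM^\iota_0$ respectively, by \eqref{eq:Kunit} and \eqref{eq:eta}. Composition with them is a bijection on invariant functionals. So it sends $f^0_{\lambda^*}$ to $u^0f^0_\lambda$, and $f_{\lambda^*}$ to $uf_\lambda$, for some $u^0,u\in\cR^\times$. By \eqref{eq:braid}, $\widehat\sG$ sends the first map to the second. Hence $u^0t_\lambda=u\,t_{\lambda^*}$.
\end{proof}

\begin{theorem}\label{thm:conv}
In either setting, $t_\lambda\in\cR^\times$ for all $\lambda\in\Lambda$.
\end{theorem}

\begin{proof}
Propositions \ref{prop:product} and \ref{prop:ratio} give $t_\lambda^2\in\cR^\times$. Now apply \eqref{eq:root}.
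\end{proof}

\section{Monodromic realisation of $K$-matrices}\label{sec7}

Theorem \ref{thm:main} is contained in the following statement.

\begin{theorem}\label{thm:precise}
In setting (A) or (B), there is at each point of $\gamma$ an equivalence of module categories
\[
\sG\colon\cM^{\KZ}_x\to\cM^\iota_x,\qquad\sG(\chi_x)=\psi_x,
\]
over the Kazhdan--Lusztig equivalence $\sF$, such that $(\id\ot\eta)\circ\sG(\cE^{\KZ})=\cE^\iota$. It depends holomorphically on $h$. If $\gamma\subset\ii\R$, the invariant inner products on the $V_\lambda$ can be scaled so that $\sF$, $\eta$ and $\sG$ are all unitary.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:conv}, the identities \eqref{eq:t} and \eqref{eq:tbraid} hold over $\cR$, and the $t_\lambda$ vanish nowhere. Lemma \ref{lem:recon} gives the equivalence $\sG$, over $\cR$ and at each point. By \eqref{eq:tbraid} it matches the braids on the object $\chi_x$. The axiom for $\cE_{M\ot L',L}$ extends this to the objects $\chi_x\ot L'$, and naturality extends it to their summands.

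Now let $\gamma\subset\ii\R$. The ring $\cR$ has the conjugation $\bar f(h)=\overline{f(-\bar h)}$, which is pointwise complex conjugation on $\gamma$. Give $L_\lambda$ and $V_\lambda$ the invariant Hermitian forms in which $v_\lambda$ has norm one. They are defined over $\cR$ and positive definite on $\gamma$, so adjoints of morphisms are defined over $\cR$.

Let $J$ be the tensor structure of $\sF$. The functor $\sF^\dagger(u)=\sF(u^*)^*$, with tensor structure $(J^*)^{-1}$, is again a tensor equivalence which is the identity modulo $h$. By uniqueness of the Drinfeld twist and Lemma \ref{lem:conv}, there is exactly one monoidal isomorphism $p\colon\sF\to\sF^\dagger$ with $p\equiv1$ modulo $h$, and it acts on $V_\lambda$ by some $p_\lambda\in\cR^\times$. Its defining conditions are
\[
p\,\sF(u)=\sF(u^*)^*\,p\qquad\text{and}\qquad J^*pJ=p\ot p .
\]
The adjoint $p^*$ satisfies them too, so $p=p^*$. Thus $p_\lambda$ is real and nowhere zero on $\gamma$, hence positive. Multiply the form on $V_\lambda$ by $p_\lambda$. The two conditions then say that $\sF$ is unitary. Next, $\eta^*\eta$ is a positive monoidal automorphism, so it is the identity by Lemma \ref{lem:conv}.

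Finally, $\sG^\dagger(u)=\sG(u^*)^*$ is another module equivalence over $\sF$, equal to $\sG$ modulo $h$. By Lemma \ref{lem:recon} it is given by scalars $r_\lambda t_\lambda$, where $r_\lambda\in1+h\cR$ and
\[
r_\lambda r_\mu=r_\nu\qquad\text{whenever }a^\nu_{\lambda\mu}\ne0 .
\]
Suppose that some $r_\lambda\ne1$. Write $r_\lambda=1+h^n\rho_\lambda+O(h^{n+1})$ for all $\lambda$, with $n$ chosen so that not all $\rho_\lambda$ vanish. Then multiplication by $\rho_\lambda$ on $L_\lambda$ is a nonzero $G$-equivariant derivation of $\C[K\backslash G]$. But the space of invariant vector fields on $K\backslash G$ is $\fp^K=0$. Hence $\sG^\dagger=\sG$, and $\sG$ is unitary.
\end{proof}

Let $M$ be an object of $\cM^{\KZ}_x$ and let $L$ be a module over $G\rtimes\langle\theta\rangle$. The cyclotomic KZ connection with fiber $M\ot L^{\ot n}$ is equivariant for signed permutations of the $z_i$. Its monodromy is therefore a representation of the braid group of type $B_n$. The same group acts on $\sG(M)\ot\sF(L)^{\ot n}$ by $\cE^\iota$ and the $R$-matrices, where $\sF(L)^\sigma$ is identified with $\sF(L)$ through $\eta$ and the action of $\theta$.

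\begin{corollary}\label{cor:KD}
These two representations are isomorphic for $x=0$ and every $h\in\C\setminus\Q$. In the Hermitian case they are also isomorphic for all $x\in\R$ and $h\in\ii\R$.
\end{corollary}

\begin{proof}
Normalize a fundamental solution in the region $0<z_1\ll\dots\ll z_n$, which is possible as there is no resonance. In this basis the generators of the braid group, suitably oriented, act by $\cE^{\KZ}$ and by the braiding of $\cD$ conjugated by associators \cite{En,DNTY1}. Apply $\sG$. The forgetful functors of the two categories correspond under $\sG$, because the categories are semisimple and $\sG$ preserves dimensions.
\end{proof}

\begin{corollary}\label{cor:ss}
Let $q$ not be a root of unity. Then each $V\in\cC$ is a semisimple $\Ui$-module. The simple $\Ui$-modules which occur correspond bijectively to the simple $K$-modules, with the same dimensions and the same branching multiplicities.
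\end{corollary}

\begin{proof}
By Theorem \ref{thm:precise}, $\cM^\iota_0$ is a semisimple category with the classical multiplicities. Dimensions are the traces of idempotents defined over $\cR$, so they are classical too. It remains to show that every nonzero submodule $N\subset V$ contains a nonzero direct summand of $V$.

The \emph{type} of a weight is its restriction to $\h^\theta$, together with its parities at the split nodes. For a type $\zeta$, let $V^+_\zeta$ be the span of the weight vectors of type $\zeta$ which are killed by all $E_j$, $j\in I_\bullet$. By \eqref{eq:Koo} with $y=0$, the parity operator at a split node $i$ is a polynomial in $\tilde B_i$. So $N$ is graded by type, and it contains a nonzero vector $v$ of some $V^+_\zeta$.

Choose $\lambda\in X_+$ of type $\zeta$ with $\langle\alpha_i^\vee,\lambda\rangle\gg0$ for all $i\in I_\circ$. This is possible because $\Lambda$ contains weights which are positive on all of $I_\circ$. Evaluation at $v_\lambda$ is a map
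\[
\Hom_{\Ui}(V_\lambda,V)\to V^+_\zeta .
\]
It is injective, since $v_\lambda$ generates $V_\lambda$ over $\Ui$ (Appendix \ref{app:sph}). At $h=0$ it is bijective, by Kostant's branching law \cite{Kos}. Both spaces have their classical dimensions, so it is bijective at $q$ as well. Hence $\Ui v\subset N$ is the image of a morphism of the semisimple category $\cM^\iota_0$. It is therefore a direct summand of $V$.
\end{proof}

For $0<q<1$ the last corollary is closely related to the work of De Commer--Matassa \cite{DM}, who left some exceptional pairs open. The test vector in its proof appears in \cite{BW}.

\begin{corollary}\label{cor:FFT}
Let $q$ not be a root of unity. Every $\Ui$-linear map between objects of $\cC$ is a linear combination of composites of $U_q(\g)$-linear maps and operators $\cK_V^{\pm1}\ot\id_W$.
\end{corollary}

\begin{proof}
Let $\Lambda'$ be the set of $\nu\in\Lambda$ for which $f_\nu$ is such a combination. By \eqref{eq:hom}, we must show that $\Lambda'=\Lambda$.

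Let $\lambda\in X_+$. By \eqref{eq:K}, the inverse $K$-matrix $V_\lambda\to V_{\sigma\lambda}$ sends $v_\lambda$ to a nonzero extremal vector of weight $\theta\lambda$. It therefore gives an invariant functional on $V_\lambda\ot V_{\sigma\lambda}^*\cong V_\lambda\ot V_{\tau\lambda}$ which is nonzero in weight $\lambda-\theta\lambda=\lambda+w_\bullet\tau\lambda$. So some $\nu\in\Lambda'$ satisfies $\lambda+w_\bullet\tau\lambda\le\nu\le\lambda+\tau\lambda$. The difference $\nu-(1-\theta)\lambda$ lies in the span of the $\alpha_j$, $j\in I_\bullet$, and is orthogonal to them. Hence $(1-\theta)\lambda\in\Lambda'$.

Now let $\beta\in\Lambda$. Since $\beta\in(1-\theta)X$, there is $\alpha$ such that $\alpha$ and $\alpha+\beta$ both lie in $(1-\theta)X_+$. Then $\alpha^*$ and $\alpha+\beta$ lie in $\Lambda'$. Evaluating \eqref{eq:const} on highest weight vectors shows that $a^{\alpha^*+\beta^*}_{\alpha^*\beta^*}\ne0$. By Proposition \ref{prop:product}, the triple product $V_{\alpha+\beta}\ot V_{\alpha^*}\ot V_{\beta^*}\to A$ therefore has a nonzero component in $V_0$. Associativity forces $a^\beta_{\alpha+\beta,\alpha^*}\ne0$, and so $\beta\in\Lambda'$.
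\end{proof}

\appendix

\section{Technical proofs}

\subsection{Proof of Lemma \ref{lem:char}}\label{app:char}

\begin{proof}
(1) For $x\in\Z$, the module $\widehat\sG(\chi_x)$ is a rank one summand of some $V\in\cC$ over $\C[[h]]$, and it reduces to $\chi_x$ modulo $h$. The eigenvalues of $\h^\theta$ on $V$ are constant, so $\h^\theta$ acts on it by $\chi_x$. A generator of nonzero $\h^\theta$-weight acts on it by zero. This applies to $E_j$, to $F_j$, and to $B_i$ for non-split $i$. For split $i$, $\tilde B_i$ acts by some $[n]_i$ with $n\in\Z$ by \eqref{eq:Koo}, and reduction modulo $h$ gives $n=\chi_x(\tilde b_i)$.

The condition that a vector of $V$ transforms by $\psi_x$ is a linear system over $\cR$. It has a nonzero formal solution, so it has a solution over $\cR$ which vanishes nowhere on $\gamma$. Thus, for $x\in\Z$, $\psi_x$ is a submodule of $V$ at every point of $\gamma$, and $\cE^\iota_{\psi_x,W}$ is defined over $\cR$ for every $W\in\cC$.

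(2) The case $h=0$ is clear, so fix $h\in\gamma\setminus\{0\}$. The value of $\psi_x$ on a noncommutative polynomial in the generators is a linear combination of functions $x^kq^{rx}$, with $k\in\Z_{\ge0}$ and $r\in\Q$. Since $q$ is positive and different from $1$, such a function which vanishes on $\Z$ vanishes on $\R$. For $x\in\Z$, $\psi_x$ is a subrepresentation of a $*$-representation. So the relations of $\Ui$, and the equations $\psi_x(b^*)=\overline{\psi_x(b)}$, hold for all real $x$.

(3) Recall that $(\id\ot\pi_V)(\cE^\iota)\in\Ui\ot\End(V)$. Its first leg is a polynomial in the $K_\mu$, $E_j$, $F_j$ and $B_i$. So $\cE^\iota_{\psi_x,V}$ is a Laurent polynomial in $y=q^{x/d}$ for some integer $d\ge1$, both for indeterminate $q$ and at each point of $\gamma\setminus\{0\}$. For indeterminate $q$, let its degrees lie between $-D$ and $D$. Lagrange interpolation gives
\[
\cE^\iota_{\psi_x,V}=\sum_{n=0}^{2D}\ell_n(h,x)\,\cE^\iota_{\psi_n,V},\qquad
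\ell_n(h,x)=q^{D(n-x)/d}\prod_{\substack{0\le k\le 2D\\k\ne n}}\frac{q^{x/d}-q^{k/d}}{q^{n/d}-q^{k/d}} .
\]
For $x\in\Z$ both sides are holomorphic on $\gamma\setminus\{0\}$, so the formula holds at every such point. By the argument in (2), it then holds there for all real $x$. The right side has the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sph}}\label{app:sph}

\begin{proof}
Put $B_j=F_j$ for $j\in I_\bullet$. By \eqref{eq:Baction}, in $\psi_x\ot V_\lambda$ we have
\begin{equation}\label{eq:tri}
B_{i_1}\cdots B_{i_k}v_\lambda=F_{i_1}\cdots F_{i_k}v_\lambda+(\text{vectors of strictly higher weight}).
\end{equation}
So $v_\lambda$ generates this module at every point of $\gamma$, and a morphism $f\colon\psi_x\ot V_\lambda\to\psi_x$ is determined by $f(v_\lambda)$.

Suppose that $f\ne0$. Comparing the actions of $\h^\theta$ gives $\lambda|_{\h^\theta}=0$. Let $i$ be split, and put $n=\langle\alpha_i^\vee,\lambda\rangle$ and $y=\chi_x(\tilde b_i)\in\R$. Restrict $f$ to the $U_{q_i}(\mathfrak{sl}_2)$-module generated by $v_\lambda$. By \eqref{eq:Koo}, $[y]_i=[y+n-2k]_i$ for some $k$. In setting (A), $y=0$ and $[\ell]_i\ne0$ for all integers $\ell\ne0$. In setting (B), the function $[\,\cdot\,]_i$ is strictly increasing on $\R$. In both cases $n=2k$. Hence $\lambda\in\Lambda$.

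Now let $\lambda\in\Lambda$. Choose words for which the vectors $F_{i_1}\cdots F_{i_k}v_\lambda$ form a basis at $h=0$. By \eqref{eq:tri}, the determinant of the corresponding vectors $B_{i_1}\cdots B_{i_k}v_\lambda$ is independent of $x$ and nonzero at $h=0$. Define $f_\lambda$ on these vectors by
\[
f_\lambda(B_{i_1}\cdots B_{i_k}v_\lambda)=\psi_x(B_{i_1})\cdots\psi_x(B_{i_k}).
\]
Then $f_\lambda$ is meromorphic along $\gamma$, regular at $0$, and polynomial in $x$. For $x\in\Z$ it is proportional to $\widehat\sG(f^0_\lambda)$, so it is $\Ui$-linear. By polynomiality it is $\Ui$-linear for all $x$.

If $f_\lambda$ had a pole at a point of $\gamma$, its leading Laurent coefficient there would be a nonzero morphism $\psi_x\ot V_\lambda\to\psi_x$. This morphism would vanish on $v_\lambda$, because $f_\lambda(v_\lambda)=1$ identically. That is impossible, so $f_\lambda$ is defined over $\cR$.
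\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} M.~Balagovi\'c and S.~Kolb, \emph{Universal K-matrix for quantum symmetric pairs}, J. Reine Angew. Math. 747 (2019), 299--353.

\bibitem{BW} H.~Bao and W.~Wang, \emph{Canonical bases arising from quantum symmetric pairs}, Invent. Math. 213 (2018), 1099--1177.

\bibitem{BM} E.~Bodish and I.~Motorin, \emph{A Kohno--Drinfeld theorem for $\iota$quantum Weyl groups}, arXiv:2608.06473.

\bibitem{Br} A.~Brochier, \emph{A Kohno--Drinfeld theorem for the monodromy of cyclotomic KZ connections}, Comm. Math. Phys. 311 (2012), 55--96.

\bibitem{DM} K.~De Commer and M.~Matassa, \emph{Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices}, Adv. Math. 366 (2020), 107029.

\bibitem{DNTY1} K.~De Commer, S.~Neshveyev, L.~Tuset and M.~Yamashita, \emph{Ribbon braided module categories, quantum symmetric pairs and Knizhnik--Zamolodchikov equations}, Comm. Math. Phys. 367 (2019), 717--769.

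\bibitem{DNTY2} K.~De Commer, S.~Neshveyev, L.~Tuset and M.~Yamashita, \emph{Comparison of quantizations of symmetric spaces: cyclotomic Knizhnik--Zamolodchikov equations and Letzter--Kolb coideals}, Forum Math. Pi 11 (2023), e14.

\bibitem{DY} K.~De Commer and M.~Yamashita, \emph{Tannaka--Kre\u{\i}n duality for compact quantum homogeneous spaces. I}, Theory Appl. Categ. 28 (2013), 1099--1138.

\bibitem{Dr} V.~Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. 1 (1990), 1419--1457.

\bibitem{En} B.~Enriquez, \emph{Quasi-reflection algebras and cyclotomic associators}, Selecta Math. 13 (2007), 391--463.

\bibitem{EE} B.~Enriquez and P.~Etingof, \emph{Quantization of classical dynamical $r$-matrices with nonabelian base}, Comm. Math. Phys. 254 (2005), 603--650.

\bibitem{He} S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Tensor structures arising from affine Lie algebras. III, IV}, J. Amer. Math. Soc. 7 (1994), 335--381, 383--453.

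\bibitem{Koh} T.~Kohno, \emph{Monodromy representations of braid groups and Yang--Baxter equations}, Ann. Inst. Fourier 37 (1987), 139--160.

\bibitem{Kol1} S.~Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. 267 (2014), 395--469.

\bibitem{Kol2} S.~Kolb, \emph{Braided module categories via quantum symmetric pairs}, Proc. Lond. Math. Soc. 121 (2020), 1--31.

\bibitem{Koo} T.~Koornwinder, \emph{Askey--Wilson polynomials as zonal spherical functions on the $SU(2)$ quantum group}, SIAM J. Math. Anal. 24 (1993), 795--813.

\bibitem{Kos} B.~Kostant, \emph{A branching law for subgroups fixed by an involution and a noncompact analogue of the Borel--Weil theorem}, in Noncommutative harmonic analysis, Progr. Math. 220, Birkh\"auser, 2004, 291--353.

\bibitem{Le1} G.~Letzter, \emph{Symmetric pairs for quantized enveloping algebras}, J. Algebra 220 (1999), 729--767.

\bibitem{Le2} G.~Letzter, \emph{Harish-Chandra modules for quantum symmetric pairs}, Represent. Theory 4 (2000), 64--96.

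\bibitem{NT} S.~Neshveyev and L.~Tuset, \emph{Notes on the Kazhdan--Lusztig theorem on equivalence of the Drinfeld category and the category of $U_q\mathfrak g$-modules}, Algebr. Represent. Theory 14 (2011), 897--948.

\bibitem{Os} V.~Ostrik, \emph{Module categories, weak Hopf algebras and modular invariants}, Transform. Groups 8 (2003), 177--206.

\bibitem{Su} M.~Sugiura, \emph{Representations of compact groups realized by spherical functions on symmetric spaces}, Proc. Japan Acad. 38 (1962), 111--113.

\bibitem{TL} V.~Toledano Laredo, \emph{A Kohno--Drinfeld theorem for quantum Weyl groups}, Duke Math. J. 112 (2002), 421--451.

\end{thebibliography}

\end{document}
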